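\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
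\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{A Central Limit Theorem in Many-Body Coulomb Dynamics,\\ Uniformly in Planck's Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ bosons with repulsive Coulomb interaction, initially in a product state, as long as the Hartree flow has neither nodes nor caustics. We prove that the fluctuations of one-particle observables are Gaussian, with an error of order $N^{-1/6}$ that is uniform in Planck's constant. This rate is optimal. We also prove that the Hartree approximation holds in trace norm if and only if $N\hbar^2\to\infty$. The central limit theorem, with its Bogoliubov variance, therefore survives the breakdown of the Hartree approximation. In particular it holds for the charged Bose gas in the thermodynamic limit at any fixed density, where there is no small coupling constant.
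\end{abstract}

\section{Introduction}

The state of $N$ bosons on the torus $\bT=\bR^3/\bZ^3$ is a normalized, permutation symmetric function $\psi_N\in L^2(\bT^N)$. If the particles are charged, it evolves according to
\begin{equation}\label{eq:H}
i\hbar\,\partial_t\psi_{N,t}=H_N\psi_{N,t},\qquad
H_N=\sum_{j=1}^N\Big(\frac{p_j^2}{2}+W(x_j)\Big)+\frac1N\sum_{i<j}G(x_i-x_j).
\end{equation}
Here $p=-i\hbar\nabla$, $W$ is a smooth external potential, and $G$ is the periodic Coulomb potential, defined by $-\Delta G=\delta-1$ and $\int G=0$. For product data $\psi_{N,0}=\ph_0^{\otimes N}$ one compares (\ref{eq:H}) with the Hartree equation
\begin{equation}\label{eq:hartree}
i\hbar\,\partial_t\ph_t=h_t\ph_t,\qquad h_t=\frac{p^2}{2}+W+G*|\ph_t|^2 .
\end{equation}

For fixed $\hbar$ this comparison is well understood. The one-particle reduced density $\gamma^{(1)}_{N,t}$ converges in trace norm to $|\ph_t\rangle\langle\ph_t|$ \cite{EY,RS,CLS}, which gives a law of large numbers. Ben Arous, Kirkpatrick and Schlein \cite{BKS} found the corresponding central limit theorem. Working on $\bR^3$ with $\hbar$ fixed, they showed that, for a one-particle observable $O$,
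\begin{equation}\label{eq:cO}
\cO_t=\frac1{\sqrt N}\sum_{j=1}^N\big(O^{(j)}-\langle\ph_t,O\ph_t\rangle\big)
\end{equation}
is asymptotically Gaussian, with a variance given by a Bogoliubov transformation. Their theorem has been extended to several observables \cite{BSS}, to singular scalings \cite{Ra} and to the Gross--Pitaevskii regime \cite{COS}, and it has been complemented by large deviation estimates \cite{KRS,RaS}. All these works concern, and use, the situation in which almost every particle remains in one orbital.

The factor $1/N$ in (\ref{eq:H}) signals weak coupling only if $\hbar$ is not too small. Set $\ell=N^{1/3}$, $y=\ell x$ and $h=\ell^2\hbar$. For $W=0$, equation (\ref{eq:H}) becomes
\begin{equation}\label{eq:jellium}
ih\,\partial_t\psi=\Big(-\frac{h^2}{2}\sum_j\Delta_{y_j}+\sum_{i<j}G_\ell(y_i-y_j)\Big)\psi,
\qquad G_\ell(y)=\ell^{-1}G(y/\ell).
\end{equation}
This is jellium at density one on a torus of side $\ell$. Its only parameter is $h$, and the usual coupling constant $r_s$ is proportional to $h^{-2}$. Thus $\hbar\sim N^{-2/3}$ is the thermodynamic limit at fixed density. A central limit theorem which is uniform in $\hbar$ has to cover a strongly correlated gas.

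For regular potentials, the mean-field limit is known to be uniform in $\hbar$ \cite{GMP,GP1}; see \cite{ChLS} for fermions with singular potentials. For the Coulomb potential, Golse and Paul \cite{GP2} derived the pressureless Euler--Poisson system as $\hbar+1/N\to0$, using the modulated energy of Serfaty \cite{Se}; see also \cite{Ro}. This is a law of large numbers around the classical flow, and it does not identify the fluctuations. In classical mechanics, Gaussian fluctuations go back to \cite{BH} for smooth forces. They have recently been obtained for the planar Coulomb force and for a range of sub-Coulomb forces in three dimensions \cite{DJ1,DJ2}. For the three-dimensional Coulomb force, a short-time law of large numbers is proved in \cite{HL}.

In this paper we assume that the density and the velocity field of $\ph_t$ are smooth and that the density is positive. For WKB data and small $\hbar$ this is the case up to the first caustic. We prove three results.
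\begin{itemize}
\item The variable $\cO_t$ is Gaussian up to an error of order $N^{-1/6}$, for all $0<\hbar\le1$. There is no cutoff in the potential and no relation between $N$ and $\hbar$ (Theorem \ref{thm:CLT}).
\item The Hartree approximation holds in trace norm if and only if $N\hbar^2\to\infty$ (Theorem \ref{thm:thr}). In particular it fails for (\ref{eq:jellium}), at every density.
\item The exponent $1/6$ cannot be improved (Theorem \ref{thm:heat}).
\end{itemize}
So the covariance predicted by Bogoliubov theory, or by the random phase approximation of Bohm and Pines \cite{BP}, is exact for these macroscopic fluctuations at any coupling and far from equilibrium.

The proof does not count excitations. We divide the wave function by $\ph_t^{\otimes N}$. In the frame moving with the Hartree velocity, the quotient evolves under a positive generator whose expectation stays of order $N^{1/3}$. The nonlinear terms in the equations for density and current fluctuations are bounded by $N^{-1/2}$ times this generator. The generator is a modulated energy in the sense of \cite{Br,Se,GP2}. Its kinetic part is also modulated by the density, as in relative entropy methods for quantum fluids \cite{BGL}, and this removes all errors in $\hbar$. The bound on the transport derivative of the potential energy is a version of the commutator estimate of \cite{Se}; see \cite{Ro2} for a survey. The splitting of $G$ with a Yukawa potential is familiar from \cite{CLY}.

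The method needs the repulsive sign and a single smooth velocity field. We prove nothing beyond caustics, nor for data with a macroscopic spread of velocities such as those of \cite{DJ1,DJ2,HL}.

\section{Relative wave functions and fluctuation dynamics}\label{sec:rep}

For a normalized solution of (\ref{eq:hartree}), let $\rho_t=|\ph_t|^2$ and $u_t=\hbar\im(\nabla\ph_t/\ph_t)$. Then $\partial_t\rho+\dv(\rho u)=0$. Fix $T>0$ and a sequence $(M_n)$. We call $\ph_t$ \emph{regular} on $[0,T]$ if it is smooth, vanishes nowhere, and
\begin{equation}\label{eq:reg}
\|\log\rho_t\|_{C^n}+\|u_t\|_{C^n}\le M_n\qquad(0\le t\le T,\ n\ge0).
\end{equation}
Constants $c,C$ may depend on $T$ and on finitely many $M_n$, but never on $N$ or on $\hbar\in(0,1]$. A function is \emph{uniformly smooth} if each of its $C^n$ norms is bounded by such a constant. The following standard fact (compare \cite{Gr,AC}) supplies regular solutions.

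\begin{proposition}\label{prop:WKB}
Let $\ph_0=\sqrt{\rho_0}\,e^{iS_0/\hbar}$, with fixed smooth $\rho_0>0$ and $S_0$. There is $T_0>0$ such that $\ph_t$ is regular on $[0,T_0]$, with bounds independent of $\hbar\in(0,1]$. If the Euler--Poisson system
\[
\partial_t\rho+\dv(\rho v)=0,\qquad \partial_tv+v\cdot\nabla v=-\nabla W-\nabla G*\rho
\]
with data $(\rho_0,\nabla S_0)$ has a smooth solution on $[0,T]$, the same is true on $[0,T]$ for all sufficiently small $\hbar$.
\end{proposition}

For example, every $T$ is allowed for planar plasma waves with $W=0$ and $(S_0'')^2<2\rho_0-1$. Indeed, the Jacobian of their flow is $\rho_0+(1-\rho_0)\cos t+S_0''\sin t>0$.

We now write $\psi_{N,t}=\ph_t^{\otimes N}w_t$, with $w_t\in\cH_t=L^2(\bT^N,\rho_t^{\otimes N})$. Operators on $\psi$ and their conjugates acting on $w$ are denoted by the same letter. Let
\[
D_t=\partial_t+\sum_ju_t(x_j)\cdot\nabla_j,\qquad
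L=-\rho^{-1}\dv(\rho\nabla\,\cdot\,),\qquad
\cK=\frac{\hbar^2}{2}\sum_jL_j .
\]
For a symmetric kernel $\kappa$, define the function of $(x_1,\dots,x_N)$
\[
\cS[\kappa]=\frac N2\iint_{x\ne y}\kappa(x,y)\,d\nu(x)\,d\nu(y),\qquad
\nu=\frac1N\sum_j\delta_{x_j}-\rho_t .
\]
We need the potential energy $\cF=\cS[G(x-y)]$ and, for a vector field $b$, its transport derivative
\[
\cC[b]=\cS\big[(b(x)-b(y))\cdot\nabla G(x-y)\big].
\]
Since $\nabla\ph/\ph=\frac12\nabla\log\rho+iu/\hbar$, every function $z$ of one particle satisfies
\begin{equation}\label{eq:conj}
(i\hbar\,\partial_t-h_t)(\ph z)=\ph\Big(i\hbar D_t-\frac{\hbar^2}2L\Big)z .
\end{equation}
Moreover $\frac1N\sum_{i<j}G(x_i-x_j)-\sum_jG*\rho(x_j)$ differs from $\cF$ by a function of time. After multiplying $w_t$ by a phase, we therefore have
\begin{equation}\label{eq:w}
i\hbar D_tw_t=\cL(t)w_t,\qquad \cL(t)=\cK+\cF+C_0\Lambda .
\end{equation}
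The constant $C_0\Lambda$ is at our disposal. We call $\Lambda$ an \emph{admissible scale} if
\[
\Lambda=N^{1/3}\qquad\text{or}\qquad \max(N^{1/4},\hbar^{-1/2})\le\Lambda\le N^{1/3}.
\]
Only $\Lambda=N^{1/3}$ is needed for the central limit theorem. Set
\[
\cQ_\eta=\frac N2\sum_{k\in2\pi\bZ^3\setminus0}\frac{|\hat\nu(k)|^2}{k^2(1+\eta^2k^2)},\qquad
[b]=\sum_{j=1}^3\Lambda^{1-j}\|\nabla^jb\|_\infty .
\]

\begin{proposition}\label{prop:coer}
One can choose $C_0$ so that, for every admissible scale, as forms on $H^1(\bT^N)$,
\begin{equation}\label{eq:coer}
\cL\ge\tfrac12(\cK+\cQ_{1/\Lambda})+\Lambda,\qquad \pm\,\cC[b]\le C\,[b]\,\cL .
\end{equation}
\end{proposition}

This is proved in Section \ref{sec:el}. We write $\cE_t[w]=\langle w,\cL(t)w\rangle$, and we denote by $\cU(t):\cH_0\to\cH_t$ the unitary solution map of (\ref{eq:w}). Product data correspond to $w_0=1$. The mean of $\cF$ under $\rho_0^{\otimes N}$ is $-\frac12\int\rho_0\,G*\rho_0\le0$, so
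\begin{equation}\label{eq:E0}
\cE_0[1]\le C_0\Lambda .
\end{equation}

The role of creation and annihilation operators is played by density and current fluctuations. For a real function $a$ and a real vector field $b$, both smooth, put $m=m[b]=-\rho^{-1}\dv(\rho b)$ and
\begin{equation}\label{eq:A}
A(a,b)=a-\int a\rho-i\hbar\Big(b\cdot\nabla-\frac m2\Big),\qquad
\cA_t(a,b)=\frac1{\sqrt N}\sum_jA(a,b)^{(j)} .
\end{equation}
The operator $A(a,b)$ is essentially self-adjoint on smooth functions in $L^2(\rho_t)$. The group $e^{i\theta A}$ acts by composition with the flow of $\hbar b$ and multiplication by a smooth function, so it preserves all Sobolev spaces. The limiting dynamics of these operators is the linear system
\begin{equation}\label{eq:adj}
D_\tau a=Vm,\qquad D_\tau b-b\cdot\nabla u=-\nabla a,\qquad\text{where}\quad Vm=G*(\rho m)+\frac{\hbar^2}4Lm .
\end{equation}

\begin{proposition}\label{prop:adj}
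For smooth data $(a_t,b_t)$ at a time $t\le T$, system (\ref{eq:adj}) has a smooth solution on $[0,t]$, which is uniformly smooth if the data are. If $b_t=0$ and $\hat a_t$ is supported in $\{\hbar k^2\le1\}$, then
\begin{equation}\label{eq:band}
\|a_\tau\|_{H^n}+\|b_\tau\|_{H^{n-1}}\le C_n\|a_t\|_{H^n}\qquad(n\in\bR).
\end{equation}
The function $\xi_\tau=\ph_\tau(a_\tau+\frac{i\hbar}2m_\tau)$ solves
\begin{equation}\label{eq:xi}
i\hbar\,\partial_\tau\xi=h_\tau\xi+2i\big(G*\im(\bar\ph\,\xi)\big)\ph .
\end{equation}
\end{proposition}

Equation (\ref{eq:xi}) says that $i\xi$ solves the linearized Hartree equation. The real-linear map $\xi_t\mapsto\xi_0$ is the counterpart of the Bogoliubov transformation of \cite{BKS}. Propositions \ref{prop:WKB} and \ref{prop:adj} are proved in Section \ref{sec:bds}.

\section{The Central Limit Theorem}\label{sec:main}

We call an observable \emph{admissible} if
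\begin{equation}\label{eq:O}
O=\int e^{i(k\cdot x+y\cdot p)}\,d\mu(k,y),\qquad \int(1+|k|+|y|)^n\,d|\mu|\le M_n\quad(n\ge0),
\end{equation}
for a complex measure $\mu$ on $2\pi\bZ^3\times\bR^3$ with $\mu(-\,\cdot)=\bar\mu$. This includes smooth functions of position, and the Weyl quantizations of real symbols that are smooth in position and Schwartz in momentum. Given $O$ and $t$, solve (\ref{eq:xi}) backwards from $\xi_t=O\ph_t$, and set
\[
\xi[O,t]=\xi_0-\langle\ph_0,\xi_0\rangle\ph_0,\qquad \sigma_t^2=\|\xi[O,t]\|^2 .
\]

\begin{theorem}\label{thm:CLT}
Let $\ph_t$ be regular on $[0,T]$, let $\psi_{N,0}=\ph_0^{\otimes N}$, and let $O$ be admissible. Then $\sigma_t\le C$, and for all $N\ge2$, $0<\hbar\le1$, $0\le t\le T$ and $s\in\bR$,
\begin{equation}\label{eq:CLT}
\Big|\big\langle\psi_{N,t},e^{is\cO_t}\psi_{N,t}\big\rangle-e^{-s^2\sigma_t^2/2}\Big|\le C|s|N^{-1/6}.
\end{equation}
More generally, let $O_1,\dots,O_n$ be admissible and let $t_1,\dots,t_n\in[0,T]$. Write $\xi_l=\xi[O_l,t_l]$ and $\widetilde\cO_l=e^{it_lH_N/\hbar}\,\cO_{l,t_l}\,e^{-it_lH_N/\hbar}$. Then
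\begin{equation}\label{eq:multi}
\Big|\big\langle\psi_{N,0},e^{i\widetilde\cO_1}\cdots e^{i\widetilde\cO_n}\psi_{N,0}\big\rangle
-\exp\Big(-\frac12\sum_l\|\xi_l\|^2-\sum_{l<l'}\langle\xi_l,\xi_{l'}\rangle\Big)\Big|\le C_nN^{-1/12}.
\end{equation}
\end{theorem}

By Esseen's inequality, the distribution function of $\cO_t$ is within $C\sigma_t^{-1/2}N^{-1/12}$ of the Gaussian one. Dividing (\ref{eq:CLT}) by $s$ and letting $s\to0$ gives a rate for the mean-field limit which is uniform in $\hbar$:
\begin{equation}\label{eq:mean}
\big|\tr O\gamma^{(1)}_{N,t}-\langle\ph_t,O\ph_t\rangle\big|\le CN^{-2/3}.
\end{equation}

As an example, take $W=0$, $\ph_t=1$ and $O=o(x)$. Solving (\ref{eq:adj}) in Fourier variables, we find
\[
\sigma_t^2=\sum_{k\ne0}|\hat o(k)|^2\Big(\cos^2\omega_kt+\frac{\hbar^2k^4}{4\omega_k^2}\sin^2\omega_kt\Big),\qquad \omega_k^2=1+\frac{\hbar^2k^4}4 .
\]
For the gas (\ref{eq:jellium}), the limiting variance is therefore $\cos^2t$ times the initial one, whatever the density. The next theorem shows that this is not a consequence of the Hartree approximation.

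\begin{theorem}\label{thm:thr}
Let $\hbar=\hbar_N\in(0,1]$. For each $N$ let $\ph_t$ be regular on $[0,T]$, with bounds independent of $N$, and let $\psi_{N,0}=\ph_0^{\otimes N}$. Then
\[
\sup_{0\le t\le T}\tr\Big|\gamma^{(1)}_{N,t}-|\ph_t\rangle\langle\ph_t|\Big|\to0
\qquad\text{if and only if}\qquad N\hbar^2\to\infty .
\]
\end{theorem}

At fixed density, the interaction also produces motion on the scale of the interparticle distance.

\begin{theorem}\label{thm:heat}
Let $W=0$, $\psi_{N,0}=1$ and $\hbar\le h_0N^{-2/3}$, with $h_0$ fixed. For every $T>0$,
\[
\liminf_{N\to\infty}\int_0^T\big\langle\psi_{N,t},\min(N^{2/3}p_1^2,1)\,\psi_{N,t}\big\rangle\,dt>0 .
\]
\end{theorem}

The admissible observable $O=1-e^{-p^2}$ satisfies $O\ge cN^{-2/3}\min(N^{2/3}p^2,1)$ and annihilates $\ph=1$. Hence the exponents in (\ref{eq:mean}) and (\ref{eq:CLT}) are optimal.

Theorem \ref{thm:CLT} follows from a statement about operators, which holds for much more general initial states.

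\begin{proposition}\label{prop:main}
Let $\ph_t$ be regular, let $O$ be admissible, let $t\le T$, and take $\Lambda=N^{1/3}$. There are uniformly smooth $a_0,b_0$ with $\ph_0\,A(a_0,b_0)1=\xi[O,t]$ such that, for all $w,w'\in H^1(\bT^N)$ and $s\in\bR$,
\begin{equation}\label{eq:main}
\Big|\Big\langle w',\Big(\cU(t)^*e^{is\cO_t}\,\cU(t)-e^{is\cA_0(a_0,b_0)}\Big)w\Big\rangle\Big|
\le\frac{C|s|}{\sqrt N}\,\cE_0[w']^{1/2}\,\cE_0[w]^{1/2}.
\end{equation}
\end{proposition}

No permutation symmetry is assumed here. For bosons and fermions alike, the fluctuations of any state with $\cE_0=o(\sqrt N)$ are transported by the linear system (\ref{eq:adj}).

\section{Key bounds on the fluctuation dynamics}\label{sec:bds}

Composition with the flow of $u$ maps $\cH_t$ unitarily onto $\cH_0$ and turns $D_t$ into $\partial_t$. It maps $A(a,b)$ and $m[b]$ to the same objects built from $\rho_0$ and the pullbacks of $a$ and $b$. Therefore, with $\dot b=D_tb-b\cdot\nabla u$,
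\begin{equation}\label{eq:Lie}
[D_t,\cA_t(a,b)]=\cA_t(D_ta,\dot b),\qquad D_t\,m[b]=m[\dot b].
\end{equation}
All error terms will be expressed through the Hermitian form
\[
\cR[b](w',w)=\int\Big(\frac{\hbar^2}2\sum_{j=1}^N\sum_{\alpha,\beta=1}^3(\partial_\alpha b_\beta+\partial_\beta b_\alpha)(x_j)\,\overline{\partial_{j\alpha}w'}\,\partial_{j\beta}w-\cC[b]\,\overline{w'}w\Big)\rho^{\otimes N}.
\]
By (\ref{eq:coer}),
\begin{equation}\label{eq:R}
|\cR[b](w',w)|\le C\,[b]\,\cE[w']^{1/2}\,\cE[w]^{1/2}.
\end{equation}

By Hardy's inequality, $\cF$ maps $H^1$ to $L^2$ and $\nabla\cF$ is a bounded form on $H^1$. Solutions of (\ref{eq:w}) with $H^2$ data lie in $C([0,T];H^2)\cap C^1([0,T];L^2)$, because the domain of $H_N$ is $H^2$. The identities below are computed for smooth functions and extend to this class by density.

\begin{lemma}\label{lm:comm}
As forms on $H^2(\bT^N)$,
\begin{equation}\label{eq:comm}
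\frac i\hbar\,[\cL,\cA(a,b)]=\cA(-Vm,\nabla a)+N^{-1/2}\,\cR[b].
\end{equation}
\end{lemma}

\begin{proof}
Since $m[\nabla a]=La$, we have $\frac{i\hbar}2[L,a]=A(0,\nabla a)$. The operator $B=b\cdot\nabla-m/2$ is antisymmetric on $L^2(\rho)$, and
\[
\partial_\alpha Bw=B\partial_\alpha w+\partial_\alpha b\cdot\nabla w-\tfrac12(\partial_\alpha m)\,w .
\]
Hence
\begin{equation}\label{eq:LB}
\begin{split}
\langle w',[L,B]w\rangle&=\langle\nabla w',\nabla Bw\rangle+\langle\nabla Bw',\nabla w\rangle\\
&=\sum_{\alpha,\beta}\int(\partial_\alpha b_\beta+\partial_\beta b_\alpha)\,\overline{\partial_\alpha w'}\,\partial_\beta w\,\rho-\frac12\int\nabla m\cdot\nabla(\overline{w'}w)\,\rho .
\end{split}
\end{equation}
The last term is $-\frac12\langle w',(Lm)w\rangle$, and $\int(Lm)\rho=0$.

It remains to compute $[\cF,\sum_jB_j]=-\sum_jb(x_j)\cdot\nabla_j\cF$. If both the particles and $\rho$ are transported by $b$, the derivative of $\cF$ is $\cC[b]$. If only $\rho$ is transported, then $\rho$ has derivative $\rho m$ and $\cF$ has derivative $-N\int G*(\rho m)\,d\nu$. Subtracting,
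\[
\sum_jb(x_j)\cdot\nabla_j\cF=\cC[b]+N\int G*(\rho m)\,d\nu .
\]
Collecting the terms gives (\ref{eq:comm}).
\end{proof}

The energy is stable under the dynamics, and also under the groups generated by the fluctuation operators. Put
\[
\|(a,b)\|_*=[b]+\|Vm\|_{H^2}+\|\nabla a\|_\infty .
\]

\begin{lemma}\label{lm:energy}
For every admissible scale, every $w\in H^2$ and every $\theta\in\bR$,
\begin{align}
\cE_t[\cU(t)w]&\le C\,\cE_0[w],\label{eq:en}\\
\cE_t[e^{i\theta\cA_t(a,b)}w]&\le\exp\big(C\hbar|\theta|\Lambda^{-1/2}\|(a,b)\|_*\big)\,\cE_t[w].\label{eq:rot}
\end{align}
\end{lemma}

\begin{proof}
We have $\frac d{dt}\int f\rho^{\otimes N}=\int(D_tf)\rho^{\otimes N}$ and $D_t\cF=\cC[u]$. Also $[D_t,\partial_{j\alpha}]=-\partial_\alpha u(x_j)\cdot\nabla_j$. For a solution of (\ref{eq:w}) it follows that
\[
\frac d{dt}\cE_t[w_t]=2\re\langle\cL w_t,D_tw_t\rangle-\cR[u](w_t,w_t)=-\cR[u](w_t,w_t).
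\]
Now (\ref{eq:R}) and Gronwall's lemma give (\ref{eq:en}).

Next, let $\|w\|=1$. Cauchy--Schwarz gives $N|\int a'\,d\nu|^2\le C\|a'\|_{H^2}^2\cQ_{1/\Lambda}$ and $|\langle w,\cA(0,b')w\rangle|^2\le2\|b'\|_\infty^2\langle w,\cK w\rangle$. By (\ref{eq:comm}), the function $e(\theta)=\cE_t[e^{i\theta\cA}w]$ therefore satisfies
\[
|e'|\le C\hbar\,\|(a,b)\|_*\big(e^{1/2}+N^{-1/2}e\big).
\]
Since $e\ge\Lambda$ and $N\ge\Lambda$, this proves (\ref{eq:rot}).
\end{proof}

We close this section with the two one-particle statements.

\begin{proof}[Proof of Proposition \ref{prop:adj}]
By (\ref{eq:Lie}), the second equation in (\ref{eq:adj}) implies $D_\tau m=-La$. Thus $z=a+\frac{i\hbar}2m$ has to satisfy
\[
D_\tau z=G*(\rho m)-\frac{i\hbar}2Lz ,
\]
which is (\ref{eq:xi}) by (\ref{eq:conj}). We look for $z=\alpha+\frac{i\hbar}2\zeta$, with $\alpha$ real and $\zeta$ complex, where
\[
D_\tau\alpha=G*(\rho\re\zeta),\qquad D_\tau\zeta=-\frac{i\hbar}2L\zeta-L\alpha,\qquad(\alpha_t,\zeta_t)=(a_t,m_t).
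\]
The function $\tilde\zeta=\sqrt\rho\,\zeta$ solves
\[
\partial_\tau\tilde\zeta+u\cdot\nabla\tilde\zeta+\tfrac12(\dv u)\tilde\zeta=\frac{i\hbar}2\Big(\Delta-\frac{\Delta\sqrt\rho}{\sqrt\rho}\Big)\tilde\zeta-\sqrt\rho\,L\alpha .
\]
The operator $i\hbar\Delta$ is antisymmetric on every $H^n$. The terms coupling $\alpha$ and $\tilde\zeta$ are bounded on $H^{n+2}\times H^n$. The usual energy estimate and Picard iteration therefore give a solution with
\[
\|\alpha_\tau\|_{H^{n+2}}+\|\zeta_\tau\|_{H^n}\le C_n\big(\|a_t\|_{H^{n+2}}+\|m_t\|_{H^n}\big)\qquad(n\in\bR).
\]
Set $a=\alpha-\frac\hbar2\im\zeta$, and define $b$ by the transport equation in (\ref{eq:adj}). Then $m[b]=\re\zeta$, since both solve $D_\tau m=-La$ with the same data. This proves existence and uniform smoothness. For (\ref{eq:band}), use in addition $\hbar\|a_t\|_{H^{n+2}}\le2\|a_t\|_{H^n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:WKB}]
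Following \cite{Gr}, write $\ph=\beta e^{iS/\hbar}$ with complex $\beta$, where $v=\nabla S$ and
\[
\partial_tv+v\cdot\nabla v=-\nabla W-\nabla G*|\beta|^2,\qquad
\partial_t\beta+v\cdot\nabla\beta+\tfrac12\beta\dv v=\frac{i\hbar}2\Delta\beta .
\]
Convolution with $\nabla G$ gains one derivative. By the Moser inequalities, $y_n=1+\|\beta\|_{H^n}+\|v\|_{H^{n+1}}$ satisfies $y_n'\le C_ny_3y_n$ for $n\ge3$, uniformly in $\hbar\in[0,1]$. This gives uniform bounds on a uniform time interval. There $\partial_t\beta$ is bounded, so $|\beta|\ge c$ after shortening the interval. Now (\ref{eq:reg}) follows from $\rho=|\beta|^2$ and $u=v+\hbar\im(\nabla\beta/\beta)$.

If the solution for $\hbar=0$ is smooth on $[0,T]$, its amplitude does not vanish there. Its distance $d$ to $(\beta,v)$ in $H^3\times H^4$ satisfies $d'\le C(1+d)d+C\hbar$ and $d(0)=0$. Hence $d=O(\hbar)$ on $[0,T]$ for small $\hbar$, and we conclude as before.
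\end{proof}

\section{Linearization of the observables}

An admissible observable is a density plus a current, up to a remainder controlled by the relative kinetic energy. It is important that the remainder has no term of order zero.

\begin{lemma}\label{lm:obs}
Fix $t\le T$ and an admissible $O$. There are uniformly smooth real $a,b$ with $O\ph_t=\ph_t(a+\frac{i\hbar}2m[b])$ and
\begin{equation}\label{eq:OA}
\big|\langle w',(\cO_t-\cA_t(a,b))w\rangle\big|\le CN^{-1/2}\,\|\cK^{1/2}w'\|\,\|\cK^{1/2}w\| .
\end{equation}
Moreover,
\begin{equation}\label{eq:Orot}
\|\cK^{1/2}e^{i\theta\cO_t}w\|\le\|\cK^{1/2}w\|+C|\theta|\,\|w\| .
\end{equation}
\end{lemma}

\begin{proof}
For functions of one particle,
\[
\langle\ph w',O\ph w\rangle=\int d\mu(k,y)\int dx\;c(x)\,\overline{w'}(x-\hbar y/2)\,w(x+\hbar y/2),
\]
where
\[
c(x)=e^{ik\cdot x}\sqrt{\rho(x-\hbar y/2)\rho(x+\hbar y/2)}\,\exp\Big(i\int_{-1/2}^{1/2}y\cdot u(x+\hbar ry)\,dr\Big).
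\]
In particular $\|c\|_{C^n}\le C_n(1+|k|+|y|)^n$. Put $f(r)=\overline{w'}(x+\hbar ry)$ and $g(r)=w(x+\hbar ry)$ for $|r|\le\frac12$. The fundamental theorem of calculus gives
\[
f(-\tfrac12)g(\tfrac12)=\frac{(fg)(-\frac12)+(fg)(\frac12)}2+\frac12\int(fg'-f'g)\,dr-\iint_{r<r'}f'(r)g'(r')\,dr\,dr' .
\]
Here $\frac12(fg'-f'g)=iy\cdot J$, with $J=\frac\hbar{2i}(\overline{w'}\nabla w-w\nabla\overline{w'})$. The first two terms therefore contribute $\int(a\,\overline{w'}w+b\cdot J)\rho$, where
\[
a\rho=\frac12\int\big(c(x-\hbar y/2)+c(x+\hbar y/2)\big)d\mu,\qquad
b\rho=i\int y\int_{-1/2}^{1/2}c(x-\hbar ry)\,dr\,d\mu .
\]
These functions are uniformly smooth. They are real because $(k,y)\mapsto(-k,-y)$ conjugates both $c$ and $\mu$. Note that $\int b\cdot J\rho=\langle w',A(0,b)w\rangle$.

The third term contributes at most $C\hbar^2\|\nabla w'\|\|\nabla w\|$. It vanishes for $w=1$, which gives the formula for $O\ph$ and $\langle\ph,O\ph\rangle=\int a\rho$. Summing over the particles proves (\ref{eq:OA}).

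The operator $\Pi=p-u+\frac{i\hbar}2\nabla\log\rho$ satisfies $\Pi(\ph w)=-i\hbar\ph\nabla w$. From (\ref{eq:O}) we get $\|[\Pi,O]\|\le C\hbar$, and hence $\|[\Pi_j,e^{i\theta\cO_t}]\|\le C|\theta|N^{-1/2}$. Taking the $\ell^2$ sum over $j$ gives (\ref{eq:Orot}).
\end{proof}

\section{Comparison of dynamics}

\begin{proposition}\label{prop:comp}
Let $(a_\tau,b_\tau)$ be a smooth solution of (\ref{eq:adj}) on $[0,t]$. Write $\cA_\tau=\cA_\tau(a_\tau,b_\tau)$ and $n_\tau=\|(a_\tau,b_\tau)\|_*$. For every admissible scale and all $w,w'\in H^1$,
\begin{equation}\label{eq:comp}
\big|\big\langle w',\big(\cU(t)^*e^{is\cA_t}\cU(t)-e^{is\cA_0}\big)w\big\rangle\big|
\le\frac{C|s|}{\sqrt N}\,\cE_0[w']^{1/2}\cE_0[w]^{1/2}\int_0^tn_\tau\,e^{C\hbar|s|\Lambda^{-1/2}n_\tau}\,d\tau .
\end{equation}
\end{proposition}

\begin{proof}
By density we may take $w,w'\in H^2$. Let $w_\tau=\cU(\tau)w$ and $w'_\tau=\cU(\tau)w'$. By (\ref{eq:Lie}), (\ref{eq:comm}) and (\ref{eq:adj}),
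\[
[D_\tau,\cA_\tau]+\frac i\hbar[\cL,\cA_\tau]=N^{-1/2}\,\cR[b_\tau].
\]
Duhamel's formula for the exponential then yields
\[
\frac d{d\tau}\langle w'_\tau,e^{is\cA_\tau}w_\tau\rangle
=\frac{is}{\sqrt N}\int_0^1\cR[b_\tau]\big(e^{-irs\cA_\tau}w'_\tau,\,e^{i(1-r)s\cA_\tau}w_\tau\big)\,dr .
\]
The computation is justified because the rotated vectors remain in $H^2$ and are $C^1$ in $r$ with values in $H^1$. Now apply (\ref{eq:R}) and Lemma \ref{lm:energy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Since $\cE_0[w]\ge N^{1/3}\|w\|^2$, we may assume $|s|\le N^{1/6}$. We may also assume $w,w'\in H^2$. Take $(a_t,b_t)$ from Lemma \ref{lm:obs} and solve (\ref{eq:adj}). By Proposition \ref{prop:adj}, $n_\tau\le C$ and $\ph_0A(a_0,b_0)1=\xi[O,t]$. Write
\[
e^{is\cO_t}-e^{is\cA_t}=is\int_0^1e^{irs\cO_t}(\cO_t-\cA_t)\,e^{i(1-r)s\cA_t}\,dr .
\]
By (\ref{eq:OA}), (\ref{eq:Orot}) and Lemma \ref{lm:energy}, the matrix element of this operator between $\cU(t)w'$ and $\cU(t)w$ is bounded by the right side of (\ref{eq:main}). Proposition \ref{prop:comp} completes the proof.
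\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CLT}]
The bound $\sigma_t\le C$ follows from the uniform smoothness of $a_0,b_0$. For (\ref{eq:CLT}) we may assume $|s|\le N^{1/6}$. By (\ref{eq:main}) and (\ref{eq:E0}), the characteristic function of $\cO_t$ is within $C|s|N^{-1/6}$ of
\[
\langle1,e^{is\cA_0}1\rangle=\langle1,e^{isA/\sqrt N}1\rangle^N,\qquad A=A(a_0,b_0).
\]
We have $\langle1,A1\rangle=0$, $\|A1\|=\sigma_t$ and $\|A^31\|\le C$. Thus $\langle1,e^{isA/\sqrt N}1\rangle$ and $e^{-s^2\sigma_t^2/2N}$ differ by at most $C|s|^3N^{-3/2}$. Both have modulus at most one, so their $N$-th powers differ by at most $C|s|^3N^{-1/2}\le C|s|N^{-1/6}$.

For (\ref{eq:multi}), let $A_l$ and $\cA_l$ be the operators at time zero associated with $(O_l,t_l)$. Taking $w'=e^{i\cA_l}w$ in (\ref{eq:main}) and using (\ref{eq:rot}), we find
\[
\big\|(e^{i\widetilde\cO_l}-e^{i\cA_l})w\big\|^2=2\re\big\langle w',(e^{i\cA_l}-e^{i\widetilde\cO_l})w\big\rangle\le CN^{-1/2}\cE_0[w].
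\]
Replace the factors in (\ref{eq:multi}) one at a time, starting from the right. The energies stay of order $N^{1/3}$ by (\ref{eq:rot}), so the total error is $O(N^{-1/12})$. We are left with the $N$-th power of
\[
\big\langle1,e^{iA_1/\sqrt N}\cdots e^{iA_n/\sqrt N}1\big\rangle
=1-\frac1N\Big(\frac12\sum_l\|\xi_l\|^2+\sum_{l<l'}\langle\xi_l,\xi_{l'}\rangle\Big)+O(N^{-3/2}).\qedhere
\]
\end{proof}

\section{The threshold for the Hartree approximation}

A particle leaves the state $\ph_t$ because it feels the random potential $\phi=G*\nu$. The energy only gives $\|\phi\|_{L^2}\lesssim(\Lambda/N)^{1/2}$. To obtain the true size $N^{-1/2}$, we apply Proposition \ref{prop:comp} to a random test function. Below, $\E_w$ denotes expectation with respect to $|w|^2\rho_t^{\otimes N}$.

\begin{lemma}\label{lm:phi}
Let $f$ be a fixed smooth real function, possibly zero, and let $w_t=\cU(t)e^{i\cA_0(f,0)}1$. If $\hbar\le N^{-1/3}$, $t\le\min(T,\hbar\sqrt N)$ and $\lambda\ge1$, then
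\[
\E_{w_t}\big(\sqrt N\|\phi\|_{L^2}-\lambda\big)_+\le C\lambda^{-1}+CN^{-1/144}\log N .
\]
\end{lemma}

\begin{proof}
Choose $\Lambda=\min\big(N^{1/3},\max(N^{1/4},\hbar^{-1/2})\big)$ and $k_0=\Lambda^{5/9}$. This scale is admissible, and the assumptions give
\[
tN^{-1/2}\le C\Lambda^{-2},\qquad \hbar k_0^2\le1 .
\]
By (\ref{eq:E0}) and Lemma \ref{lm:energy}, $\cE_t[w_t]\le C\Lambda$. Split $\phi=\phi_<+\phi_>$ at frequency $k_0$. Since $N\|\phi_>\|^2\le4k_0^{-2}\cQ_{1/\Lambda}$, we have $\E_{w_t}\sqrt N\|\phi_>\|\le C\Lambda^{-1/18}$.

Let $g$ be a standard Gaussian vector in the space of real functions with frequencies $0<|k|\le k_0$, equipped with the $L^2$ norm. Solve (\ref{eq:adj}) with $(a_t,b_t)=(G*g,0)$. Then $\cA_t=\sqrt N\int g\phi$, so that
\[
\E_g\,e^{is\cA_t}=e^{-s^2X^2/2},\qquad X=\sqrt N\|\phi_<\| .
\]

We claim that $\E_g\,n_\tau\le Ck_0^{7/4}$. Suppose a linear map $S$ has norm $K$ from $L^2$ to $H^{7/4}$. By Sobolev embedding, the Gaussian field $Sg$ satisfies $\E_g|Sg(x)|^2\le CK^2$ and $\E_g|Sg(x)-Sg(y)|^2\le CK^2|x-y|^{1/2}$. Kolmogorov's continuity theorem then gives $\E_g\|Sg\|_\infty\le CK$. By (\ref{eq:band}), this applies to $\nabla^jb_\tau$ with $K=Ck_0^{3/4+j}$, and to $\nabla a_\tau$ with $K=Ck_0^{3/4}$. Finally, $\|Vm_\tau\|_{H^2}\le C\|g\|$, whose mean is at most $Ck_0^{3/2}$. This proves the claim.

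As $n_\tau$ is a seminorm of a Gaussian vector, $k_0^{-7/4}n_\tau$ has bounded exponential moments of every order. Note also that $\hbar\le k_0^{-7/4}$. For $|s|\le1$ and $w=w'=w_0$, the average over $g$ of the right side of (\ref{eq:comp}) is therefore at most
\[
C|s|\,tN^{-1/2}\Lambda k_0^{7/4}\le C|s|\Lambda^{-1/36}.
\]
At time zero, conjugation with $e^{i\cA_0(f,0)}$ adds $\frac\hbar N\sum_j(b_0\cdot\nabla f)(x_j)$ to $\cA_0$. Together with (\ref{eq:band}), this gives
\[
\|\cA_0w_0\|\le C\big(\|a_0\|_{L^2}+\hbar\|b_0\|_{H^1}\big)\le C\|G*g\|_{L^2}.
\]
The mean square of the right side is bounded, because $G\in L^2$. Since $1-\cos x\le x^2/2$, we conclude that
\[
\E_{w_t}\big(1-e^{-s^2X^2/2}\big)\le Cs^2+C|s|\Lambda^{-1/36}.
\]
With $s=1/r$ we get $\PP(X\ge r)\le Cr^{-2}+C\Lambda^{-1/36}r^{-1}$ for $r\ge1$. Always $X\le C\sqrt N$, so integration over $r\ge\lambda$ proves the lemma.
\end{proof}

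\begin{proof}[Proof of Theorem \ref{thm:thr}]
Let $w_t=\cU(t)1$. Let $P$ be the projection onto functions that are constant in $x_1$, and let $Q=1-P$. Then $\|Qw_t\|^2=1-\langle\ph_t,\gamma^{(1)}_{N,t}\ph_t\rangle$. Convergence in trace norm is thus equivalent to $d_N:=\sup_{t\le T}\|Qw_t\|\to0$.

The projection $P$ commutes with $D_t$ and $\cK$. The part of $\cF$ that depends on $x_1$ is $\phi_1(x_1)$, where $\phi_1=\phi-\frac1NG(\cdot-x_1)$. The function $\phi_1$ is determined by $x_2,\dots,x_N$, and $\|\phi-\phi_1\|_{L^2}\le C/N$.

\emph{Sufficiency.} Let $N\hbar^2\to\infty$. If $\hbar\ge N^{-1/3}$, take $\Lambda=N^{1/4}$. Poincar\'e's inequality, symmetry and (\ref{eq:en}) give
\[
\|Qw_t\|^2\le C\Lambda/(N\hbar^2)\le CN^{-1/12}.
\]
If $\hbar\le N^{-1/3}$, apply Cauchy--Schwarz in $x_1$ and then Lemma \ref{lm:phi}. For large $N$ and all $t\le T$,
\[
\Big|\frac d{dt}\|Qw_t\|^2\Big|\le\frac2\hbar\big|\langle Qw_t,\phi_1(x_1)Pw_t\rangle\big|\le\frac C\hbar\,\E_{w_t}\|\phi_1\|_{L^2}\le\frac C{\hbar\sqrt N}.
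\]
In both cases $d_N\to0$.

\emph{Necessity.} Suppose that, along a subsequence, $N\hbar^2$ is bounded and $d_N\to0$. Fix $k\in2\pi\bZ^3\setminus0$ and let
\[
f(x)=\cos(k\cdot x),\qquad X_t=\cA_t(f,0),\qquad w'_t=\cU(t)e^{iX_0}1 .
\]
Put $e_t=-\rho_t^{-1}\Delta f$, and let $Z=|1\rangle\langle e_t|$ act on the first particle. The functions $e_t$, $D_te_t$ and $Le_t$ are orthogonal to the constants in $L^2(\rho_t)$. Hence $y(t)=\langle w'_t,Zw_t\rangle$ satisfies
\[
|y(t)|\le Cd_N,\qquad y'(t)=\frac i\hbar\big\langle w'_t,[\phi_1(x_1),Z]\,w_t\big\rangle+O(d_N).
\]
We have $Z=ZQ$ and $Z\phi_1P=\langle e_t,\phi_1\rangle P$, with $\langle e_t,\phi_1\rangle=N^{-1/2}X_t+O(1/N)$. Therefore
\[
[\phi_1(x_1),Z]=-N^{-1/2}X_t+O(1/N)+BQ .
\]
Here $B$ acts on the first particle, with norm at most $C\|\phi_1\|_{L^2}$ for fixed $x_2,\dots,x_N$. We bound $\sqrt N\|\phi_1\|$ by $\lambda+(\sqrt N\|\phi_1\|-\lambda)_+$ and apply Lemma \ref{lm:phi} to both $w_t$ and $w'_t$. This gives
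\[
\sqrt N\,|\langle w'_t,BQw_t\rangle|\le C\lambda d_N+C/\lambda+o(1).
\]
Since $\lambda$ is arbitrary, uniformly for $t\le\min(T,\hbar\sqrt N)$,
\[
\hbar\sqrt N\,y'(t)=-i\langle w'_t,X_tw_t\rangle+o(1).
\]
The solution of (\ref{eq:adj}) with data $(f,0)$ at time $t$ equals $(f,0)+O(t)$ in $C^1$ at time zero. Dividing (\ref{eq:comp}) by $s$ and letting $s\to0$, we obtain
\[
\langle w'_t,X_tw_t\rangle=\langle e^{iX_0}1,X_01\rangle+O(t)+o(1)=-iv\,e^{-v/2}+O(t)+o(1).
\]
The last step is the classical central limit theorem, and $v\in[c,1]$ is the variance of $f$ under $\rho_0$. Take $t=\eps\hbar\sqrt N$ with a small fixed $\eps>0$. Then $|y(t)-y(0)|\ge c\eps$ for large $N$, which contradicts $|y|\le Cd_N$.
\end{proof}

\section{Correlations at fixed density}

In this section we prove Theorem \ref{thm:heat}, in the variables of (\ref{eq:jellium}). Let $\pi_j=-ih\nabla_{y_j}=\ell p_j$, and let $\langle\cdot\rangle_t$ denote expectation in $\psi=\psi_{N,t}$. This state is invariant under simultaneous translations. Put
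\[
K(t)=\langle\pi_1^2\rangle_t,\qquad I(t)=\langle\min(\pi_1^2,1)\rangle_t .
\]
The total energy is conserved and equal to zero. We use the identity (\ref{eq:split}) below with $\eta=\lambda/\ell$. For fixed $\lambda\ge1$ and large $N$, it gives
\begin{equation}\label{eq:bal}
K(t)+\frac2\ell\langle\cQ_{\lambda/\ell}\rangle_t+\frac1N\Big\langle\sum_{i\ne j}Y(y_i-y_j)\Big\rangle_t\le\lambda^2+\frac C\lambda ,
\end{equation}
where $Y$ is the $\ell$-periodization of $e^{-|y|/\lambda}/(4\pi|y|)$. In particular $K\le C$ and $\langle\cQ_{1/\ell}\rangle_t\le C\ell$.

Assume, for a contradiction, that $\int_0^TI\,dt\to0$ along a subsequence.

\medskip\noindent\emph{Step 1: $K_*:=\sup_{t\le T}K(t)\to0$.} The idea is that particles which do not move cannot lower their potential energy. Let $g$ and $\nabla_jg$ be bounded. Splitting at $|\pi_j|=r\ge1$, we get
\begin{equation}\label{eq:slow}
|\langle g\psi,\pi_j\psi\rangle|\le\|g\|_\infty\,r\sqrt I+r^{-1}\|\pi_jg\psi\|\,\|\pi_j\psi\|\le CI^{1/4},
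\end{equation}
on choosing $r=I^{-1/4}$.

Let $Y^\delta\le Y$ be defined like $Y$, with $|y|$ replaced by $(y^2+\delta^2)^{1/2}$. Its first two derivatives are bounded by $C_\delta Y^\delta$. Let $\chi(s)\le s$ be smooth and nondecreasing, equal to $s$ on $[0,M]$ and constant on $[2M,\infty)$. Define
\[
F=\sum_i\chi(\Phi_i),\qquad \Phi_i=\sum_{j\ne i}Y^\delta(y_i-y_j).
\]
Any unit ball contains a bounded number of particles with $\Phi_i\le2M$. Hence $\nabla_jF$ and $\nabla_j^2F$ are bounded independently of $N$. Since $\frac d{dt}\langle F\rangle_t=\sum_j\re\langle(\nabla_jF)\psi,\pi_j\psi\rangle$, (\ref{eq:slow}) gives $\langle F\rangle_t=\langle F\rangle_0+o(N)$, uniformly on $[0,T]$.

Initially the positions are independent and uniform, and $\chi(s)\ge s-s^2/M$. Thus $\langle F\rangle_0/N\ge\int Y^\delta-C_\lambda/M-o(1)$. From (\ref{eq:bal}),
\[
\limsup K_*\le\frac C\lambda+\Big(\lambda^2-\int Y^\delta\Big)+\frac{C_\lambda}M .
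\]
Let $M\to\infty$ and $\delta\to0$, recalling that $\int Y=\lambda^2$. Then let $\lambda\to\infty$.

\medskip\noindent\emph{Step 2: close pairs must separate.} Let $B_r$ be the ball of radius $r$ around the origin, and let $\eps$ be small. Choose smooth cutoffs $\beta_0,\beta_1,\beta_2$ with values in $[0,1]$, equal to one on $B_{1/2},B_{\eps/2},B_1$ and supported in $B_1,B_\eps,B_2$ respectively. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,-\frac12]$ and $\vartheta=1$ on $[0,\infty)$. Put $n_l=\sum_j\beta_l(y_j)$ and
\[
\Theta=\vartheta(n_1-2)\,\vartheta(2-n_2),\qquad \Xi_j=\Theta\,\beta_0(y_j)\,y_j,\qquad Z=\frac12\sum_j(\Xi_j\cdot\pi_j+\pi_j\cdot\Xi_j).
\]
On the support of $\Theta$ there are exactly two particles in $B_1$, and both lie in $B_\eps$. Initially $\langle\Theta\rangle_0\ge c\eps^6$. Since $|\nabla\beta_l|^2\le C_\eps\beta_l$,
\[
\sum_k\Big(|\nabla_k\Theta|^2+\sum_j|\nabla_k\Xi_j|^2+|\nabla_k\dv\Xi|^2\Big)\le C_\eps ,
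\]
and only particles in $B_2$ contribute. By translation invariance, $\sum_j\|1_{B_2}(y_j)\pi_j\psi\|^2=|B_2|K$. We apply (\ref{eq:LB}) on configuration space, with the vector field $\Xi$ and Lebesgue measure. Together with Step 1, this gives, for fixed $\eps$ and uniformly on $[0,T]$,
\begin{equation}\label{eq:vir}
\langle Z\rangle_t=o(1),\qquad\langle\Theta\rangle_t=\langle\Theta\rangle_0+o(1),\qquad
\frac d{dt}\langle Z\rangle_t=\Big\langle\sum_j\Xi_j\cdot F_j\Big\rangle_t+o(1).
\end{equation}
Here $F_j=-\sum_{k\ne j}\nabla G_\ell(y_j-y_k)$ is the force on particle $j$.

Let $\omega$ be a smooth radial mollifier supported in $B_{1/4}$. Set $E=-\sum_k(\nabla G_\ell*\omega)(\cdot-y_k)$ and $E^*=\sup_{B_1}|E|$. The field $\nabla G_\ell$ is harmonic away from the origin. So the force of the other particles on a member of the pair is $E+O(1)$, and
\begin{equation}\label{eq:force}
\sum_j\Xi_j\cdot F_j\ge\Theta\Big(\frac1{8\pi\eps}-C-2\eps E^*\Big),
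\end{equation}
with $C$ independent of $\eps$.

Let $e=\sum_{|\alpha|\le2}|\partial^\alpha E|^2$. Then $(E^*)^2\le C\int_{B_2}e$, and Plancherel's theorem gives $\langle\int e\rangle_t\le C\ell^2\langle\cQ_{1/\ell}\rangle_t\le CN$. Let $\Theta_z$ be the translate of $\Theta$ centered at $z$. If $\Theta_z\ne0$, then $z$ is within $\eps$ of a particle that has only one other particle within distance $\frac12$. A ball of radius three contains a bounded number of such particles. Hence $\int_{B_2+y}\Theta_z\,dz\le C\eps^3$ for every $y$. Averaging over translations, we find $\langle\Theta(E^*)^2\rangle_t\le C\eps^3$, so that
\[
2\eps\langle\Theta E^*\rangle_t\le\frac{\langle\Theta\rangle_t}{32\pi\eps}+C\eps^6 .
\]
By (\ref{eq:vir}) and (\ref{eq:force}), $\frac d{dt}\langle Z\rangle_t\ge c\eps^5-C\eps^6-o(1)$. For small $\eps$ this contradicts $\langle Z\rangle_t=o(1)$ on $[0,T]$. \qed

\section{Electrostatic estimates}\label{sec:el}

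It remains to prove Proposition \ref{prop:coer}. Let $Y_\eta$ be the periodization of $e^{-|x|/\eta}/(4\pi|x|)$, so that $\int Y_\eta=\eta^2$. Then
\[
G=G^\eta+Y_\eta-\eta^2,
\]
where $G^\eta$ has mean zero and Fourier coefficients $k^{-2}(1+\eta^2k^2)^{-1}$. The function $G^\eta$ is Lipschitz, and $G^\eta(0)\le C/\eta$. Therefore
\begin{equation}\label{eq:split}
\cF=\cQ_\eta+\cS[Y_\eta]-\tfrac12G^\eta(0)+\tfrac12\eta^2 .
\end{equation}
The short-range terms are handled by the following lemma, in which $\kappa\nu=\int\kappa(\cdot,y)\,d\nu(y)$.

\begin{lemma}\label{lm:short}
Let $A>0$ and let $\Lambda$ be admissible. There is $\eta\in[c_A/\Lambda,1/\Lambda]$ with the following property. Suppose that $0\le\kappa(x,y)\le4Y_{2\eta}(x-y)$, and that $N\|\kappa\nu\|_{L^2}^2\le A\eta^2\cQ_\eta$ for all configurations. Then
\[
\cS[\kappa]\ge-\tfrac14(\cK+\cQ_\eta)-C_A\Lambda .
\]
\end{lemma}

\begin{proof}
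If $\Lambda=N^{1/3}$, take $\eta=1/\Lambda$. Dropping the nonnegative terms gives $\cS[\kappa]\ge-CN\eta^2=-C\Lambda$.

Otherwise we use the kinetic energy to average each particle over a ball. Let $R=\delta/\Lambda$ and $\eta=\delta R$, with $\delta$ small. Then $R^4\hbar^{-2}\le\delta^4$ and $NR^4\le1$. Let $\omega$ be the normalized indicator function of the ball of radius $R$, and let $\chi=\omega*\omega$. We claim that, for real $f$ with $|f|\le R^2$ and $\psi\in H^1(\bT)$,
\begin{equation}\label{eq:avg}
\int f|\psi|^2\ge\int\chi*(f-R^{-2}f^2)\,|\psi|^2-CR^4\int|\nabla\psi|^2 .
\end{equation}
Indeed, let $f_B,\psi_B$ be the averages over a ball $B$ of radius $R$. Then
\begin{align*}
\int_B(f-f_B)|\psi|^2&=2\re\,\overline{\psi_B}\int_Bf\,(\psi-\psi_B)+\int_B(f-f_B)|\psi-\psi_B|^2\\
&\ge-R^{-2}(f^2)_B\int_B|\psi|^2-3R^2\int_B|\psi-\psi_B|^2 .
\end{align*}
Poincar\'e's inequality and integration over the center of $B$ give (\ref{eq:avg}).

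Put $\Phi=\kappa\nu$ and $\Phi_j=\Phi-\frac1N\kappa(\cdot,x_j)$. The function $\Phi_j$ does not depend on $x_j$, and $\Phi\ge\Phi_j\ge-C\eta^2\ge-R^2$. Moreover
\[
2\cS[\kappa]=\sum_j\Phi_j(x_j)-N\int\Phi\rho .
\]
We bound $\Phi_j$ from below by $\min(\Phi_j,R^2)$, and apply (\ref{eq:avg}) in the variable $x_j$ to $\psi=(\sqrt\rho)^{\otimes N}w$. In the smoothed terms we may then replace $\Phi_j$ by $\Phi$, at a cost of at most $C/(NR)$ per particle. With $f=\min(\Phi,R^2)$ and $F=f-R^{-2}f^2$, we obtain the form inequality
\[
2\cS[\kappa]\ge N\int F\;\chi*(\nu+\rho)-N\int\Phi\rho-\frac CR-CR^4(\hbar^{-2}\cK+N).
\]
Now $|F|\le2|\Phi|$, $|F-\Phi|\le2R^{-2}\Phi^2$ and $|\chi*\rho-\rho|\le CR^2$. Since $\hat\chi\le C(1+R^2k^2)^{-2}$, we also have $N\|\chi*\nu\|^2\le CR^{-2}\cQ_\eta$. The first two terms are therefore at least
\[
-CN\big(\|\Phi\|\,\|\chi*\nu\|+R^{-2}\|\Phi\|^2+R^6\big)\ge-C(\sqrt A\,\delta+A\delta^2)\,\cQ_\eta-C .
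\]
The lemma follows for small $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coer}]
We may assume $[b]=1$. Let $\eta\le1/\Lambda$ and $\kappa_b(x,y)=(b(x)-b(y))\cdot\nabla Y_\eta(x-y)$. We first check that the kernels $Y_\eta$ and $2Y_{2\eta}\pm\kappa_b$ satisfy the hypotheses of Lemma \ref{lm:short}, with a universal $A$.

Since $(1+r)e^{-r}\le2e^{-r/2}$, we have $|\kappa_b|\le2Y_{2\eta}$. This gives the pointwise bounds. Put $g=Y_\eta*\nu$. Comparing Fourier coefficients,
\[
N\|g\|^2\le2\eta^2\cQ_\eta,\qquad\|Y_{2\eta}*\nu\|\le4\|g\| .
\]
Next, $\kappa_b\nu=b\cdot\nabla g-\dv Y_\eta*(b\nu)$ and $\nu=(\eta^{-2}-\Delta)g$. Hence
\[
(\eta^{-2}-\Delta)\,\kappa_b\nu=-\Delta b\cdot\nabla g-2\sum_{\alpha,\beta}\partial_\alpha b_\beta\,\partial_\alpha\partial_\beta g-(\dv b)(\eta^{-2}-\Delta)g .
\]
Test this identity against $Y_\eta*f$ and move all derivatives off $g$. Since $\|\nabla^jY_\eta*f\|\le\eta^{2-j}\|f\|$ for $j\le2$, we get $\|\kappa_b\nu\|\le C\|g\|$. This verifies the hypotheses, and we fix $\eta$ as in the lemma.

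By (\ref{eq:split}) and the lemma,
\[
\cK+\cF\ge\tfrac34(\cK+\cQ_\eta)-C\Lambda .
\]
Since $\cQ_\eta\ge\cQ_{1/\Lambda}$, the first inequality in (\ref{eq:coer}) follows for large $C_0$. Using (\ref{eq:split}) at scale $2\eta$, we also have $\cS[Y_{2\eta}]\le\cF+C\Lambda\le C\cL$. The lemma, applied to $2Y_{2\eta}\mp\kappa_b$, now gives $\pm\cS[\kappa_b]\le C\cL$.

It remains to bound the contribution of $G^\eta$ to $\cC[b]$. Its kernel is continuous and vanishes on the diagonal. We may therefore include the diagonal and, by approximation, take $\nu$ smooth. With $q=G^\eta*\nu$ we have $\nu=-\Delta q+\eta^2\Delta^2q$, and the contribution is $N\int(b\cdot\nabla q)\,\nu$. Integrating by parts, and summing over repeated indices,
\begin{align*}
\int(b\cdot\nabla q)\,\nu={}&\int\Big(\partial_\alpha b_\beta\,\partial_\alpha q\,\partial_\beta q-\tfrac12\dv b\,|\nabla q|^2\Big)\\
&+\eta^2\int\Big(\Delta b\cdot\nabla q+2\partial_\alpha b_\beta\,\partial_\alpha\partial_\beta q-\tfrac12\dv b\,\Delta q\Big)\Delta q .
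\end{align*}
In absolute value this is at most $C(\|\nabla q\|^2+\eta^2\|\Delta q\|^2)=2C\cQ_\eta/N$. As $\cQ_\eta\le C\cL$, the proof is complete.
\end{proof}

\end{document}
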